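\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,paralist}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{corollary}[stat]{Corollary}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{OP}{Open Problem}
\numberwithin{equation}{section}

\title{\bf Survival constants, and distant clearings for\\
fractional Brownian motion among Poisson traps}
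\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the survival of a $d$-dimensional fractional Brownian motion of index
$H\in(0,1)$ among Poisson traps. We extend the Donsker--Varadhan theorem on the
Wiener sausage to every $d$ and $H$, with a limit that is an explicit function
of a small-ball constant. We also extend Sznitman's almost-sure asymptotics in a
frozen environment. There, a particle that survives until time $T$ travels a
distance $T^{H+1/2+o(1)}$ if the traps are soft, and $T^{\min(1,H+1/2)+o(1)}$ if
they are hard and of low density. As a result, the soft and hard constants differ
exactly when $H>1/2$. The method also yields the annealed survival constant of a
random string.
\end{abstract}

\noindent{\it Keywords:} Fractional Brownian motion, Poisson traps, Wiener
sausage, small-ball probabilities.\\
\noindent{\it AMS 2020 subject classification:}
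Primary: 60G22, 60K37; Secondary: 60F10, 60H15.

\section{Introduction and main results}

Let $X=\{X(t)\}_{t\ge0}$ be a random motion in $\R^d$, and scatter traps in space
according to an independent Poisson process. The trapping problem asks how fast
the probability that $X$ survives until time $T$ decays. The problem is called
\emph{annealed} if one averages over the traps, and \emph{quenched} if one
freezes them. For Brownian motion, Donsker and Varadhan \cite{DV} proved that the
logarithm of the annealed probability is asymptotic to $-cT^{d/(d+2)}$, and
Sznitman \cite{S93,S98} proved that the logarithm of the quenched probability is
asymptotic to $-c'T/(\log T)^{2/d}$. Both constants are expressed through the
principal Dirichlet eigenvalue of a ball. There are extensions to many other
Markov processes; see for instance Antal \cite{An} for random walks, and Kaleta
and Pietruska-Pa\l uba \cite{KP} for L\'evy processes.

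All of this work rests on the generator of the motion and on its spectrum.
Fractional Brownian motion, the basic Gaussian model of anomalous diffusion, has
no generator when its index is not $1/2$. Its small-ball constant exists by Li and
Linde \cite{LL}, and Chen, Li, Rosi\'nski, and Shao \cite{CLRS} have obtained
large deviations for its local times. Oshanin \cite{O} has considered its trapping
problem on the line by nonrigorous methods. But as far as we know, neither the
annealed nor the quenched problem has been solved for any $H\neq1/2$ in any
dimension $d\ge2$. For a related model, the random string, Athreya, Joseph, and
Mueller \cite{AJM} have found annealed upper and lower bounds whose constants do
not match.

In this paper we show that:
\begin{compactenum}
\item[(1)] The Donsker--Varadhan theorem holds for fractional Brownian motion,
with a small-ball constant in place of the eigenvalue (Theorem \ref{th:ann}); and
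\item[(2)] Sznitman's theorem holds too, but its constant acquires a new factor
that records how far the particle can afford to travel. When $H>1/2$, this factor
distinguishes hard traps from soft ones (Theorem \ref{th:que}).
\end{compactenum}

Fix $d\ge1$ and $H\in(0,1)$. Let $B$ be a process in $\R^d$ whose coordinates are
independent fractional Brownian motions with $B(0)=0$ and
$\E(|B_i(t)-B_i(s)|^2)=|t-s|^{2H}$. We write $\|f\|_T=\sup_{t\in[0,T]}|f(t)|$,
where $|\cdot|$ is the Euclidean norm. The small-ball constant
\begin{equation}\label{lambda}
\lambda=\lambda(d,H)=-\lim_{\varepsilon\downarrow0}\varepsilon^{1/H}
\log\P\{\|B\|_1\le\varepsilon\}
\end{equation}
exists in $(0,\infty)$; see Lemma \ref{lem:sb}. When $H=1/2$ it is the principal
Dirichlet eigenvalue of $-\frac12\Delta$ in the unit ball. Its numerical value
is not known otherwise. Let $\cB(x,r)$ be the closed ball of center $x$ and radius
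$r$, let $\omega_d$ be the volume of $\cB(0,1)$, and set
\[
q=dH,\qquad \Lambda(v)=\lambda\,(\omega_d/v)^{1/q}\qquad[v>0].
\]
By scaling, $\Lambda(v)$ is the exponential cost, per unit of time, of staying in
a centered ball of volume $v$.

Let $\Pi$ be a Poisson process on $\R^d$ of intensity $\nu>0$, independent of $B$.
The symbols $\bP$ and $\bE$ refer to $\Pi$, whereas $\P$ and $\E$ refer to the
motion. Fix $a>0$ and a bounded Borel function $\varphi\ge0$ that vanishes outside
$\cB(0,a)$ and is bounded away from zero near the origin. Define
\[
\cO=\bigcup_{y\in\Pi}\cB(y,a)\qquad\text{and}\qquad
V(x)=\sum_{y\in\Pi}\varphi(x-y).
\]
The survival probability is $Z_T=\E\,\Xi_T$, where
\[
\Xi_T=\begin{cases}
\one\{B(t)\notin\cO\text{ for all }t\le T\}&\text{for \emph{hard} traps},\\[2pt]
\exp\big(-\int_0^TV(B(t))\,\d t\big)&\text{for \emph{soft} traps}.
\end{cases}
\]
The first of these weights never exceeds the second.

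\begin{theorem}\label{th:ann}
For hard traps and for soft traps,
$\lim_{T\to\infty}T^{-q/(1+q)}\log\bE Z_T=-\kappa$, where
\[
\kappa=\kappa(d,H,\nu)=\min_{v>0}\{\nu v+\Lambda(v)\}
=(1+q)(\nu\omega_d)^{1/(1+q)}(\lambda/q)^{q/(1+q)}.
\]
\end{theorem}

The same proof applies to the Riemann--Liouville process \eqref{RS}. For that
process with $d=1$, the exponent $2H/3$ is proposed in \cite{O}. The correct
exponent is $H/(1+H)$, and the two agree only at $H=1/2$.

Let $\Sigma_T=\bigcup_{t\le T}\cB(B(t),a)$ denote the sausage of $B$, and
$|\Sigma_T|$ its volume. For hard traps, $\bE Z_T=\E\exp(-\nu|\Sigma_T|)$. Thus
Theorem \ref{th:ann} also gives the lower tail of that volume.

\begin{corollary}\label{cor:sausage}
For every $v>0$,
\[
\lim_{T\to\infty}T^{-q/(1+q)}\log\P\big\{|\Sigma_T|\le vT^{q/(1+q)}\big\}=-\Lambda(v).
\]
\end{corollary}

Our upper bound is unaffected by the addition of an independent process to the
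motion, subject to a mild growth condition. This lets us close the gap in
\cite{AJM} for a string of fixed length $J>0$ among hard traps. Let $u$ solve
$\partial_tu=\frac12\partial_x^2u+\dot W$ on the circle $\R/J\Z$, with $u(0)=0$,
where $\dot W$ is an $\R^d$-valued space-time white noise independent of $\Pi$.

\begin{corollary}\label{cor:string}
As $T\to\infty$,
\[
\log\bE\,\P\{u(t,x)\notin\cO\text{ for all $t\le T$ and all $x$}\}
\sim-\kappa(d,\tfrac12,\nu)\,(T/J)^{d/(d+2)}.
\]
\end{corollary}

We turn to the quenched problem. Hard traps can enclose the origin, so in that
case we work on the event $\Omega_0$ that the origin lies in an unbounded component
of $\R^d\setminus\cO$. We also assume that $d\ge2$ and $\nu a^d\le c_d$, where
$c_d>0$ depends only on $d$ and is chosen in \S\ref{sec:clear}. These assumptions
ensure that $\bP(\Omega_0)>0$. Nothing of the kind is assumed for soft traps.

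\begin{theorem}\label{th:que}
Let $\gamma=H+\frac12$ for soft traps, and $\gamma=\min(1,H+\frac12)$ for hard traps.
Then $\bP$-almost surely (on $\Omega_0$, for hard traps),
\begin{equation}\label{que}
\lim_{T\to\infty}\frac{(\log T)^{1/q}}{T}\log Z_T
=-\lambda\left(\frac{\nu\omega_d}{d\gamma}\right)^{1/q},
\end{equation}
and, for every $\beta\in(0,\gamma)$,
\begin{equation}\label{travel}
\lim_{T\to\infty}Z_T^{-1}\,\E\big[\Xi_T\,;\ T^\beta<\|B\|_T\le T^\gamma\big]=1.
\end{equation}
\end{theorem}

For Brownian motion $\gamma=1$ in both cases. When $H>1/2$, a particle that
survives among soft traps moves faster than ballistically. It can therefore reach
larger clearings than it could among hard traps.

Our starting point is the method that Khoshnevisan, Kim, and Mueller \cite{KKM} use
to identify small-ball constants for the stochastic heat equation. They compare two
processes that differ by an independent smooth Gaussian process. Anderson's
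inequality removes the smooth process in one direction, and a metric entropy bound
shows that it is cheap to suppress in the other. They then localize the noise in
time to produce independent blocks, and find exceptional points by balancing the
number of available sites against the cost of a rare event. We use all three steps.
For fractional Brownian motion itself, the comparison goes back to \cite{LL}.

The new difficulty is that the complement of the traps is neither convex nor
symmetric. We replace Anderson's inequality by the rearrangement inequality of
Brascamp, Lieb, and Luttinger \cite{BLL}, applied to sets that vary with time.
This disposes at once of the shape of the holes between the traps and of the memory
of the process. Rearrangement of path integrals is due to Luttinger \cite{Lu}, and
Peres and Sousi \cite{PS} used time-dependent sets for the Brownian sausage. The
smoothing and coarse-graining steps below are modeled on \cite{DV} and \cite{S98}
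respectively. The strategy of traveling to a clearing and waiting there is
Sznitman's. That the cost of travel can alter the quenched asymptotics was
observed for jump processes in \cite{KP}.

We leave two questions unanswered.

\begin{OP}
Under the annealed law conditioned on survival, does $T^{-H/(1+q)}\Sigma_T$ approach
a ball? This appears to require a stability version of Lemma \ref{lem:bll}.
\end{OP}

\begin{OP}
Does Theorem \ref{th:que} hold for hard traps whenever $\bP(\Omega_0)>0$? Our upper
bound holds at every density; only the lower bound uses $\nu a^d\le c_d$.
\end{OP}

Throughout, $|A|$ is the Lebesgue measure of $A\subset\R^d$. The letters $c$ and $C$
denote positive, finite constants that do not depend on $T$ and can change from line
to line.

Section \ref{sec:det} treats a non-random set of traps with small holes. In Section
\ref{sec:cg} we apply that estimate to Poisson traps and prove Theorem \ref{th:ann}.
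The corollaries are derived in Section \ref{sec:cor}, and Theorem \ref{th:que} is
proved in Section \ref{sec:que}.

\section{The case of non-random traps}\label{sec:det}

We use the representation $B=R+S$ of Mandelbrot and Van Ness \cite{MV}, where
\begin{equation}\label{RS}\begin{split}
R(t)&=c_H\int_0^t(t-s)^{H-1/2}\,\d W(s),\\
S(t)&=c_H\int_{-\infty}^0\big[(t-s)^{H-1/2}-(-s)^{H-1/2}\big]\,\d W(s).
\end{split}\end{equation}
Here $W$ is a two-sided Brownian motion in $\R^d$ and $c_H$ is a normalizing constant.
The Riemann--Liouville process $R$ and the process $S$ are independent, continuous,
and self-similar of index $H$. Let $\F_s=\sigma(W(t);\,0\le t\le s)$. If we split the
first integral at time $s$, then we find that
\begin{equation}\label{renew}
R(s+t)=R_s(t)+Y_s(t)\qquad[t\ge0],
\end{equation}
where $R_s$ is a copy of $R$ that is independent of $\F_s$, and $Y_s$ is continuous
and $\F_s$-measurable.

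A \emph{$\delta$-cube} is a set of the form $\delta(z+[0,1)^d)$ with $z\in\Z^d$. For a
Borel set $A\subset\R^d$, let $A_\delta(x)=\delta^{-d}|A\cap Q|$, where $Q$ is the
$\delta$-cube that contains $x$. We think of
\[
D_{\delta,\varepsilon}(A)=\{x\in\R^d:\ A_\delta(x)<\varepsilon\}
\]
as the holes of $A$. The main result of this section is the following.

\begin{proposition}\label{pr:det}
Fix $v>0$, $\varepsilon\in(0,1)$, and $\mu\in(0,\Lambda(v))$. There exist
$K,L,M,\delta>0$ with the following property. If $A\subset\R^d$ is a Borel set and
\begin{equation}\label{holes}
\sup_{x\in\R^d}|D_{\delta,\varepsilon}(A)\cap\cB(x,M)|\le v,
\end{equation}
then for all $T>0$ and all continuous $h:\R_+\to\R^d$,
\[
\E\exp\Big(-K\int_0^T\one_A(R(t)+h(t))\,\d t\Big)\le\e^{-\mu(T-L)}.
\]
\end{proposition}

The uniformity in $h$ is what will stand in for the Markov property.

\subsection{The small-ball constant}

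We recall two facts. Anderson's inequality \cite{A} says that
$\P\{\|X+f\|_T\le r\}\le\P\{\|X\|_T\le r\}$ for every continuous centered Gaussian
process $X$ and every continuous non-random $f$. The second fact is a special case
of \cite[Lemma 2.2]{T}.

\begin{lemma}[Talagrand]\label{lem:T}
Let $X$ be a real, continuous, centered Gaussian process with $X(0)=0$, and let $p>0$.
Suppose that, for all $\varepsilon\in(0,1)$, the interval $[0,1]$ can be covered by
$C\varepsilon^{-p}$ balls of radius $\varepsilon$ in the metric
$\|X(t)-X(s)\|_{L^2(\P)}$. Then there exists $C'$ such that
$\P\{\|X\|_1\le\varepsilon\}\ge\exp(-C'\varepsilon^{-p})$ for all $\varepsilon\in(0,1)$.
\end{lemma}

The next lemma is in \cite{LL} when $d=1$. We give the short proof, in the form used
in \cite[\S2]{KKM}.

\begin{lemma}\label{lem:sb}
There exists $\lambda\in(0,\infty)$ such that, both for $X=R$ and for $X=B$,
\[
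\log\P\{\|X\|_T\le r\}=-(\lambda+o(1))\,Tr^{-1/H}\qquad\text{as }Tr^{-1/H}\to\infty.
\]
\end{lemma}

\begin{proof}
By self-similarity we may take $r=1$. Let $p(T)=\P\{\|R\|_T\le1\}$. Anderson's
inequality and \eqref{renew} yield $p(s+t)\le p(s)p(t)$. Since $p(1)<1$, the limit
$\lambda=-\lim_{T\to\infty}T^{-1}\log p(T)$ exists in $(0,\infty]$. Each coordinate of $R$
satisfies $\|R_i(t)-R_i(s)\|_{L^2(\P)}\le|t-s|^H$. Therefore Lemma \ref{lem:T}, with exponent
$1/H$, and the independence of the coordinates show that $\lambda<\infty$.

Another appeal to Anderson's inequality gives $\P\{\|B\|_T\le1\}\le p(T)$. For the
converse, differentiate \eqref{RS} to see that $\|S_i'(t)\|_{L^2(\P)}\le Ct^{H-1}$, whence
$\|S_i(t)-S_i(s)\|_{L^2(\P)}\le C|t^H-s^H|$. Thus Lemma \ref{lem:T} applies to $S_i$ with exponent
$1$. For every fixed $\rho\in(0,1)$, independence and scaling now yield
\begin{align*}
\P\{\|B\|_T\le1\}&\ge\P\{\|R\|_T\le1-\rho\}\,\P\{\|S\|_T\le\rho\}\\
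&\ge\exp\big(-(\lambda+o(1))(1-\rho)^{-1/H}T-CT^H/\rho\big).
\end{align*}
Because $H<1$, the last term is $o(T)$. Let $\rho\downarrow0$ to finish.
\end{proof}

\subsection{Rearrangement and smoothing}

The inequality of Brascamp, Lieb, and Luttinger \cite{BLL} states that if
$f_1,\ldots,f_m$ are nonnegative measurable functions on $\R^d$ that vanish at
infinity, and $(b_{ij})$ is a real $m\times n$ matrix, then
\begin{equation}\label{BLL}
\int_{(\R^d)^n}\prod_{i=1}^mf_i\Big(\sum_{j=1}^nb_{ij}x_j\Big)\d x\le
\int_{(\R^d)^n}\prod_{i=1}^mf_i^*\Big(\sum_{j=1}^nb_{ij}x_j\Big)\d x,
\end{equation}
where $f^*$ is the symmetric decreasing rearrangement of $f$.

\begin{lemma}\label{lem:bll}
Let $\{(t,x):x\in D_t\}$ be a Borel subset of $[0,L]\times\R^d$, and suppose that
$|D_t|\le\omega_dr^d$ for every $t$. Then for all $K>0$,
\[
\E\exp\Big(-K\int_0^L\one\{R(t)\notin D_t\}\,\d t\Big)\le
\E\exp\Big(-K\int_0^L\one\{|R(t)|>r\}\,\d t\Big).
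\]
\end{lemma}

\begin{proof}
Fix $t_1,\ldots,t_n\in(0,L]$. The coordinates of $R$ are i.i.d.\ centered Gaussian
processes. Hence $(R(t_i))_{i\le n}$ has the law of $(\sum_jb_{ij}\xi_j)_{i\le n}$, where
the $b_{ij}$ are real numbers and $\xi_1,\ldots,\xi_n$ are independent standard normal
vectors in $\R^d$. Apply \eqref{BLL} to the $n$ indicator functions $\one_{D_{t_i}}$ and
the $n$ densities of the $\xi_j$. The latter are their own rearrangements, so
\[
\P\{R(t_i)\in D_{t_i}\text{ for all }i\}\le\P\{|R(t_i)|\le r\text{ for all }i\}.
\]
Now let the $t_i$ be the points of an independent Poisson process of rate $K$ on
$[0,L]$, and average. The two sides become the two sides of the asserted inequality.
\end{proof}

Next we show that the process cannot tell $\one_A$ from its local average.

\begin{lemma}\label{lem:smooth}
There exists $C=C(d,H)$ such that, for all Borel sets $A$, continuous functions $h$, and
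$\delta,L>0$,
\[
\E\bigg(\Big|\int_0^L(\one_A-A_\delta)(R(t)+h(t))\,\d t\Big|^2\bigg)\le C\delta L^{2-H}.
\]
\end{lemma}

\begin{proof}
The function $g=\one_A-A_\delta$ satisfies $|g|\le1$ and has mean zero on every
$\delta$-cube. Let $p$ be a Gaussian density with covariance $\sigma^2I$ and any mean,
and let $p_Q$ be its average over $Q$. The $L^1$ Poincar\'e inequality on cubes gives
\[
\Big|\int gp\Big|\le\sum_Q\int_Q|p-p_Q|\le C\delta\int|\nabla p|\le C\delta/\sigma,
\]
where the sum is over all $\delta$-cubes. Put $X=R+h$. By \eqref{renew}, if $s<t$ then the
conditional law of $X(t)$ given $\F_s$ is Gaussian with covariance $c(t-s)^{2H}I$.
Therefore $|\E[g(X(s))g(X(t))]|\le C\delta(t-s)^{-H}$. Integrate this over $0<s<t<L$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:det}}

Define $r$ by $\omega_dr^d=v$, so that $\Lambda(v)=\lambda r^{-1/H}$. We choose the
parameters in the following order. By Lemma \ref{lem:sb} there exist $L,\theta>0$ with
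\[
\P\{\|R\|_L\le r\}+3\theta\le\e^{-\mu L}.
\]
Since $R$ is continuous, $\int_0^L\one\{|R(t)|>r\}\,\d t$ vanishes exactly when
$\|R\|_L\le r$. By bounded convergence, we can choose $K_0$ such that
\[
\E\exp\Big(-K_0\int_0^L\one\{|R(t)|>r\}\,\d t\Big)\le\P\{\|R\|_L\le r\}+\theta.
\]
Choose $M$ such that $\P\{\|R\|_L>M\}\le\theta$, and put $K=K_0/\varepsilon$. Finally,
choose $\delta$ so small that the bound of Lemma \ref{lem:smooth} is at most $(\theta/K)^2$.

Suppose that $A$ satisfies \eqref{holes}, and write
\[
D=D_{\delta,\varepsilon}(A),\qquad D_t=(D-h(t))\cap\cB(0,M).
\]
Then $|D_t|\le v$ for all $t$, no matter what $h$ is. The function $x\mapsto\e^{-Kx}$ is
$K$-Lipschitz on $\R_+$, and $KA_\delta\ge K_0\one_{D^c}$. Consequently,
\begin{align*}
\E\,\e^{-K\int_0^L\one_A(R+h)\,\d t}
&\le\E\,\e^{-K\int_0^LA_\delta(R+h)\,\d t}+\theta\\
&\le\E\,\e^{-K_0\int_0^L\one\{R(t)+h(t)\notin D\}\,\d t}+\theta\\
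&\le\E\,\e^{-K_0\int_0^L\one\{R(t)\notin D_t\}\,\d t}+2\theta\ \le\ \e^{-\mu L}.
\end{align*}
The third inequality holds because the two integrals agree when $\|R\|_L\le M$, and the
fourth follows from Lemma \ref{lem:bll}.

By \eqref{renew}, given $\F_{jL}$, the process $(R+h)(jL+\cdot)$ is a copy of $R$ plus a
known continuous function. So the preceding bound holds conditionally on each block
$[jL,(j+1)L]$. Successive conditioning over the $\lfloor T/L\rfloor$ complete blocks in
$[0,T]$ proves the proposition.\qed

\section{Coarse graining, and proof of Theorem \ref{th:ann}}\label{sec:cg}

We now estimate the chance that the Poisson traps, viewed on a large scale $\ell$,
violate \eqref{holes} somewhere in a ball of radius $N$. The result serves both the
annealed and the quenched problem.

\begin{proposition}\label{pr:env}
Fix $v>0$, $\mu\in(0,\Lambda(v))$, and $\nu'\in(0,\nu)$. There exist $C$ and $\ell_0$ such
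that, for all $\ell\ge\ell_0$ and $N\ge1$, there is an event $\cG$, determined by $\Pi$, with
\begin{equation}\label{Gc}
\bP(\cG^c)\le CN^d\exp(-\nu'v\ell^d),
\end{equation}
on which the following holds for all $T>0$ and all continuous $h$:
\begin{equation}\label{onG}
\E\Big[\e^{-\int_0^TV(R(t)+h(t))\,\d t}\,;\ \|R+h\|_T\le N\Big]
\le C\exp\big(-\mu T\ell^{-1/H}\big).
\end{equation}
\end{proposition}

\begin{proof}
There exist $b,s_0>0$ such that $\varphi\ge b$ on $\cB(0,s_0\sqrt d)$. Let
$\psi(\varepsilon)=-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon)$, and choose
$\varepsilon\in(0,1/2)$ such that
\[
\nu(1-\varepsilon)-(2/s_0)^d\psi(\varepsilon)\ge\nu'.
\]
Take $K,L,M,\delta$ from Proposition \ref{pr:det}. Then take $\ell_0\ge1$ such that
$b\ell_0^{1/H}\ge K$ and $\delta\ell_0\ge s_0$.

Let $\ell\ge\ell_0$ and $s=\delta\ell/\lceil\delta\ell/s_0\rceil$. Then $s\in[s_0/2,s_0]$, and every
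$\delta\ell$-cube is a union of $s$-cubes. Say that an $s$-cube is \emph{occupied} if it
contains a point of $\Pi$; in that case $V\ge b$ throughout the cube. Say that a
$\delta$-cube is \emph{relevant} if it meets $\cB(0,N/\ell)$. Let $A$ consist of all
$\delta$-cubes that are not relevant, together with all $x$ for which $\ell x$ lies in an
occupied $s$-cube. Put $D=D_{\delta,\varepsilon}(A)$, which is a union of relevant cubes.

Let $\mathcal U$ be the family of all unions $U$ of relevant $\delta$-cubes with $|U|>v$ and
diameter at most $2M+2\delta\sqrt d$. It has at most $CN^d$ members. Define $\cG$ to be the
event that no member of $\mathcal U$ is contained in $D$.

Fix $U\in\mathcal U$. The set $\ell U$ consists of $m=|U|(\ell/s)^d$ cubes of side $s$, which are
unoccupied independently with probability $\exp(-\nu s^d)$. If $U\subset D$, then at most
$\varepsilon m$ of them are occupied. Hence
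\[
\bP\{U\subset D\}\le\sum_{j\le\varepsilon m}\binom mj\e^{-\nu s^d(m-j)}
\le\e^{m\psi(\varepsilon)-\nu s^d(1-\varepsilon)m}\le\e^{-\nu'|U|\ell^d}.
\]
Sum over $U$ to obtain \eqref{Gc}.

On $\cG$, condition \eqref{holes} holds. Otherwise the cubes of $D$ that meet some ball
$\cB(x,M)$ would form a member of $\mathcal U$. Let $\tilde R(t)=\ell^{-1}R(\ell^{1/H}t)$, which is a
copy of $R$, and define $\tilde h$ likewise. When $\|R+h\|_T\le N$, the rescaled path visits
only relevant cubes, and so
\[
\int_0^TV(R+h)\,\d t\ge b\ell^{1/H}\int_0^{T\ell^{-1/H}}\one_A(\tilde R+\tilde h)\,\d t.
\]
Since $b\ell^{1/H}\ge K$, Proposition \ref{pr:det} yields \eqref{onG}.
\end{proof}

We state the annealed upper bound in the generality that the string requires.

\begin{lemma}\label{lem:up}
Let $X=R+Y$, where $Y$ is continuous and $R,Y,\Pi$ are independent. Suppose that
$\P\{\|X\|_T>T^2\}\le C\e^{-T}$ for all $T\ge1$. Then
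\[
\limsup_{T\to\infty}T^{-q/(1+q)}\log\bE\,\E\exp\Big(-\int_0^TV(X(t))\,\d t\Big)\le-\kappa.
\]
\end{lemma}

\begin{proof}
Set $N=T^2$ and $\ell=T^{H/(1+q)}$, so that $\ell^d=T\ell^{-1/H}=T^{q/(1+q)}$. Fix
$\eta\in(0,1)$ and define
\[
\nu'=(1-\eta)\nu,\qquad v_j=j\eta,\qquad\mu_j=(1-\eta)\Lambda(v_j).
\]
Choose $n$ with $\nu'v_n\ge\kappa$. For $1\le j\le n$, let $\cG_j$ be the event that Proposition
\ref{pr:env} provides for $(v_j,\mu_j,\nu')$. Let $\cG_0=\varnothing$, so that \eqref{Gc} holds
trivially for $j=0$. Every environment belongs to $\cG_n^c$ or to $\cG_{j-1}^c\cap\cG_j$ for some
$j\le n$. We condition on $Y$ and use \eqref{onG} with $h=Y$. For large $T$, this shows that
the expectation in the lemma is at most
\[
C\e^{-T}+CT^{2d}\e^{-\kappa\ell^d}+CT^{2d}\sum_{j=1}^n\exp\big(-(\nu'v_{j-1}+\mu_j)\ell^d\big).
\]
Moreover,
$\nu'v_{j-1}+\mu_j\ge(1-\eta)(\nu v_j+\Lambda(v_j))-\nu\eta\ge(1-\eta)\kappa-\nu\eta$.
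Let $T\to\infty$ and then $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ann}]
Scaling and the Gaussian tail of $\|B\|_1$ give
\begin{equation}\label{tail}
\P\{\|B\|_T>x\}\le C\exp(-cx^2T^{-2H})\qquad[x,T>0].
\end{equation}
Thus Lemma \ref{lem:up} applies with $Y=S$. This proves the upper bound for soft traps, and
hence for hard traps.

For the lower bound, let $\ell=T^{H/(1+q)}$ and $v=\omega_dr^d$, where $r>0$. If $\Pi$ has no point
in $\cB(0,r\ell+a)$ and $\|B\|_T\le r\ell$, then $\Xi_T=1$ in both models. By Lemma \ref{lem:sb},
\[
\bE Z_T\ge\exp\big(-(\nu v+\Lambda(v)+o(1))\ell^d\big).
\]
The function $\nu v+\Lambda(v)$ is minimal when $v^{1+1/q}=\lambda\omega_d^{1/q}/(q\nu)$, where it equals
$(1+q)\nu v$. This gives the stated value of $\kappa$.
\end{proof}

\section{Proofs of Corollaries \ref{cor:sausage} and \ref{cor:string}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:sausage}]
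Let $\ell=T^{H/(1+q)}$ and $\omega_dr^d=v$. If $\|B\|_T\le r\ell-a$, then $|\Sigma_T|\le v\ell^d$. So the
lower bound follows from Lemma \ref{lem:sb}. For the upper bound, take $\nu=-\Lambda'(v)>0$.
Because $\Lambda$ is convex, $\kappa=\nu v+\Lambda(v)$ for this $\nu$. Markov's inequality and Theorem
\ref{th:ann} then yield
\[
\P\{|\Sigma_T|\le v\ell^d\}\le\e^{\nu v\ell^d}\,\E\,\e^{-\nu|\Sigma_T|}
=\exp\big(-(\Lambda(v)+o(1))\ell^d\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:string}]
Here we take $H=1/2$, so that $R$ is a standard Brownian motion. As in \cite{AJM}, we separate
the center of mass $\bar u(t)=J^{-1}\int_0^Ju(t,x)\,\d x$ from the rest. The Fourier modes of $u$ are
independent. Hence $t\mapsto\bar u(Jt)$ is a standard Brownian motion, independent of $w=u-\bar u$.

The nonzero modes are Ornstein--Uhlenbeck processes. Summing their variances shows that $w$ has
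bounded variance, and that $\E(|w(t,x)-w(s,y)|^2)\le C(|t-s|^{1/2}+|x-y|)$. By Dudley's bound and
Gaussian concentration, applied on each unit time interval,
\begin{equation}\label{w}
\P\Big\{\sup_{t\le T}\sup_x|w(t,x)|>z\Big\}\le CT\e^{-cz^2}\qquad[T\ge1,\ z>0].
\end{equation}
In particular, $X(t)=u(Jt,0)$ satisfies the hypotheses of Lemma \ref{lem:up}. If the string avoids
$\cO$ until time $T$, then $X$ avoids $\cO$ until time $T/J$. This proves the upper bound.

Conversely, let $\ell=(T/J)^{1/(d+2)}$ and $v=\omega_dr^d$. The string survives if the following three
independent events occur: $\|\bar u\|_T\le r\ell$; $|w|\le\log T$ until time $T$; and $\Pi$ has no point in
$\cB(0,r\ell+\log T+a)$. By \eqref{w}, the probability of the second event tends to one. The product of
the other two probabilities is $\exp(-(\Lambda(v)+\nu v+o(1))\ell^d)$. Optimize over $v$.
\end{proof}

\section{Proof of Theorem \ref{th:que}}\label{sec:que}

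Throughout this section we write
\[
\tau(T)=T/(\log T)^{1/q}.
\]
The right-hand side of \eqref{que} is $-\Lambda(d\gamma/\nu)$. The reason is that the largest clearing
within distance $T^\beta$ of the origin has volume about $(d\beta/\nu)\log T$. The following
proposition makes this precise, and identifies $\gamma$ as the limit of the affordable values of $\beta$.

\begin{proposition}\label{pr:que}
The following statements hold $\bP$-almost surely.
\begin{compactenum}
\item[\rm(a)] For every $\beta>0$,
\[
\limsup_{T\to\infty}\tau(T)^{-1}\log\E[\Xi_T\,;\ \|B\|_T\le T^\beta]\le-\Lambda(d\beta/\nu).
\]
\item[\rm(b)] $\E[\Xi_T\,;\ \|B\|_T>T^\gamma]\le C\e^{-cT}$ for all large $T$.
\item[\rm(c)] $\liminf_{T\to\infty}\tau(T)^{-1}\log Z_T\ge-\Lambda(d\gamma/\nu)$, provided that $\Omega_0$ occurs
if the traps are hard.
\end{compactenum}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:que}, given Proposition \ref{pr:que}]
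Since $\tau(T)=o(T)$, part (a) with $\beta=\gamma$ and part (b) give the upper bound in \eqref{que}.
Part (c) gives the lower bound. The function $\Lambda$ is strictly decreasing. Therefore, when
$\beta<\gamma$, the expectations in (a) and (b) are both $o(Z_T)$. This proves \eqref{travel}.
\end{proof}

\subsection{The upper bounds}

\begin{proof}[Proof of Proposition \ref{pr:que}(a)]
It suffices to consider soft traps and, by monotonicity, rational $\beta$. Fix $v>d\beta/\nu$ and
$\mu\in(0,\Lambda(v))$, and choose $\nu'<\nu$ with $\nu'v>d\beta$. Let $\cG_k$ be the event of Proposition
\ref{pr:env} for $\ell=(k\log2)^{1/d}$ and $N=2^{(k+1)\beta}$. Then
\[
\bP(\cG_k^c)\le C2^{-k(\nu'v-d\beta)}.
\]
By the Borel--Cantelli lemma, $\cG_k$ occurs for all large $k$. If $2^k\le T<2^{k+1}$, then $T^\beta\le N$
and $T\ell^{-1/H}\ge\tau(T)$. Condition on $S$ and apply \eqref{onG} with $h=S$ to get
\[
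\E[\Xi_T\,;\ \|B\|_T\le T^\beta]\le C\e^{-\mu\tau(T)}\qquad\text{for all large }T.
\]
Now let $\mu\uparrow\Lambda(v)$ and $v\downarrow d\beta/\nu$ along sequences.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:que}(b)]
When $\gamma=H+\frac12$ this follows from \eqref{tail}. It remains to treat hard traps with $\gamma=1$.
Let $Y_n$ be the $\P$-probability that $B$ reaches distance $n$ from the origin before it meets $\cO$.
The $a$-neighborhood of any curve from the origin to distance $n$ contains $\lfloor n/(2a)\rfloor$
disjoint open balls of radius $a$. By Fubini's theorem, $\bE Y_n\le C\e^{-2cn}$ for some $c>0$. Hence
$\bE\sum_n\e^{cn}Y_n<\infty$, and so $Y_n\le\e^{-cn}$ for all large $n$, almost surely. Finally,
$\E[\Xi_T\,;\ \|B\|_T>T]\le Y_{\lfloor T\rfloor}$.
\end{proof}

\subsection{Clearings and corridors}\label{sec:clear}

We first choose the constant $c_d$ for hard traps. Call $z\in\Z^d$ \emph{good} if the closed cube
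$az+[-a/2,a/2]^d$ does not meet $\cO$, and \emph{bad} otherwise. A \emph{path} in $\Z^d$ has
nearest-neighbor steps. Two sites are \emph{$*$-adjacent} if their $\ell^\infty$-distance is one. A
\emph{bad cluster} is a maximal $*$-connected set of bad sites.

A site is bad with probability at most $p=\nu(3a)^d$, and sites in the same residue class modulo $4$
are bad independently. So, if $p\le1$, then $m$ given sites are all bad with probability at most
$p^{m/4^d}$. The number of $*$-connected sets of $m$ sites that contain a given site grows at most
exponentially in $m$. Therefore we can choose $c_d$ so small that $\nu a^d\le c_d$ implies
\begin{equation}\label{peierls}
\bP\{z\text{ lies in a bad cluster of at least $m$ sites}\}\le\e^{-m}\qquad[m\ge1].
\end{equation}
Since $d\ge2$, the Peierls argument in a coordinate plane shows that, after decreasing $c_d$,
\[
\vartheta=\bP\{0\text{ is joined to infinity by a path of good sites}\}>0.
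\]

For the rest of the section, fix $v$ and $\beta$ with
\begin{equation}\label{vbeta}
0<\nu v/d<\beta<\gamma,\qquad\text{and define $r_k$ by}\qquad\omega_dr_k^d=v(k+1)\log2.
\end{equation}

\begin{lemma}\label{lem:clear}
Almost surely, for all large $k$ there exists $z_k\in\Z^d$ with $|z_k|_\infty\le2^{k\beta}$ such that $\Pi$
has no point in $\cB(az_k,r_k+a)$. For hard traps we may require, in addition, that a path of good sites
joins $z_k$ to a site at $\ell^\infty$-distance $k^2$ from $z_k$.
\end{lemma}

\begin{proof}
A given ball of radius $r_k+a$ is empty with probability $2^{-k(\nu v+o(1))}$. The additional requirement
has probability at least $\vartheta$. Both events are decreasing in $\Pi$, so they are positively
correlated by the Harris--FKG inequality for Poisson processes \cite[Theorem 2.2]{MR96}. Thus a given site
has the required properties with probability $2^{-k(\nu v+o(1))}$.

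These properties depend only on the points of $\Pi$ within distance $Ck^2$. For large $k$ they are
therefore independent across the sites of $k^3\Z^d$. There are $2^{k(d\beta+o(1))}$ such sites with
$|z|_\infty\le2^{k\beta}$. The probability that all of them fail is at most
$\exp(-2^{k(d\beta-\nu v+o(1))})$, which is summable by \eqref{vbeta}.
\end{proof}

To reach the clearing among hard traps we use two known facts. First, $\R^d\setminus\cO$ has almost surely
at most one unbounded component; see Meester and Roy \cite{MR94}. Second, let $\cA\subset\Z^d$ be finite
and $*$-connected. Let $\partial\cA$ be the set of sites that are $*$-adjacent to $\cA$ and are joined to
infinity by a path in $\Z^d\setminus\cA$. Then any two sites of $\partial\cA$ are joined by a path in
$\partial\cA$; see Kesten \cite[Lemma 2.23]{K} and Tim\'ar \cite{Ti}.

\begin{lemma}\label{lem:corr}
Consider hard traps. Almost surely on $\Omega_0$, there exist $\rho,C>0$, which depend on $\Pi$, with the
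following property. For all large $k$, there is a polygonal curve from $0$ to $az_k$ that has at most
$Ck2^{k\beta}$ segments, each of length at most $a$, and whose closed $\rho$-neighborhood does not meet $\cO$.
\end{lemma}

\begin{proof}
By ergodicity, some site $z_0$ is joined to infinity by a path of good sites. The point $az_0$ lies in the
unique unbounded component of the open set $\R^d\setminus\cO$. On $\Omega_0$ we can therefore join $0$ to $az_0$
by a fixed polygonal curve at positive distance from $\cO$. A path of good sites, multiplied by $a$, stays at
distance at least $a/2$ from $\cO$. So it suffices to join $z_0$ to $z_k$ by a path of at most $Ck2^{k\beta}$
good sites.

By \eqref{peierls} and the Borel--Cantelli lemma, for all large $k$ every bad cluster that meets
$[-2^k,2^k]^d$ has at most $2dk$ sites. Let $\cA$ be such a cluster. The finite components of
$\Z^d\setminus\cA$ lie in the smallest box that contains $\cA$, and so have $\ell^\infty$-diameter at most $2dk$.
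This is less than $k^2$ when $k$ is large. Hence both $z_0$ and $z_k$ are joined to infinity in
$\Z^d\setminus\cA$.

Take a shortest path from $z_0$ to $z_k$. It has at most $C2^{k\beta}$ sites, and it lies in $[-2^k,2^k]^d$
because $\beta<1$. Suppose that it meets a bad cluster $\cA$. The site just before its first visit to $\cA$ is
joined to $z_0$ outside $\cA$, and the site just after its last visit is joined to $z_k$ outside $\cA$. Both
sites thus belong to $\partial\cA$. Replace the portion between them by a self-avoiding path in $\partial\cA$.
The new portion has at most $3^d\cdot2dk$ sites, and all of them are good since $\cA$ is maximal.

Each replacement removes at least one bad site and introduces none. After at most $C2^{k\beta}$
replacements we obtain the required path.
\end{proof}

\subsection{The lower bound}

The following lemma bounds the cost of following a prescribed route.

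\begin{lemma}\label{lem:CM}
Let $n\ge1$. Suppose that $f\in C^2(\R;\R^d)$ vanishes on $(-\infty,0]$, is constant on $[n,\infty)$, and
satisfies $|f'|\le m$ and $|f''|\le m$. For $t_0>0$ put $h(t)=f(nt/t_0)$. Then, for every symmetric Borel set
$\mathcal E$ of continuous paths,
\[
\P\{B-h\in\mathcal E\}\ge\exp\big(-Cm^2(n^2+n^{1+2H})\,t_0^{-2H}\big)\,\P\{B\in\mathcal E\},
\]
where $C$ depends only on $d$ and $H$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{\mathcal H}$ be the Cameron--Martin norm of $B$. The Cameron--Martin formula and the symmetry of
$\mathcal E$ give $\P\{B-h\in\mathcal E\}\ge\exp(-\frac12\|h\|_{\mathcal H}^2)\P\{B\in\mathcal E\}$. By self-similarity,
$\|h\|^2_{\mathcal H}=(n/t_0)^{2H}\|f\|_{\mathcal H}^2$.

Put $g=f'$, so that $f(t)=(2\pi)^{-1}\int(\e^{it\xi}-1)(i\xi)^{-1}\hat g(\xi)\,\d\xi$. In the spectral
representation of $B$, the kernel is a constant multiple of $(\e^{it\xi}-1)|\xi|^{-H-1/2}$. Therefore
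\[
\|f\|_{\mathcal H}^2\le C\int_{\R}|\xi|^{2H-1}|\hat g(\xi)|^2\,\d\xi.
\]
We have $|\hat g|\le mn$, and $\int(1+\xi^2)|\hat g|^2\,\d\xi\le Cm^2n$ by Plancherel's theorem. Use the first
bound where $|\xi|\le1/n$. Elsewhere $|\xi|^{2H-1}\le(1+n^{1-2H})(1+\xi^2)$, and we use the second. It follows
that $\|f\|^2_{\mathcal H}\le Cm^2(n^{2-2H}+n)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:que}(c)]
Let $2^k\le T<2^{k+1}$ with $k$ large, and let $t_0=T^{1-\eta}$, where $\eta\in(0,1)$ is chosen below. By
Lemma \ref{lem:sb} and \eqref{vbeta},
\begin{equation}\label{wait}
\log\P\{\|B\|_T\le r_k\}=-(\Lambda(v)+o(1))\tau(T).
\end{equation}
Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

\emph{Soft traps.} Let $h(t)=az_k\chi(t/t_0)$, and suppose that $\|B-h\|_T\le r_k$. After time $t_0$ the path
lies in $\cB(az_k,r_k)$, where $V=0$. Before that time it lies in $\cB(0,CT^\beta)$. Poisson tail bounds and
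the Borel--Cantelli lemma show that, almost surely, $V\le C\log T$ on the latter ball for all large $T$. We
apply Lemma \ref{lem:CM} with $n=1$ and $m=CT^\beta$ to find that
\[
Z_T\ge\exp\big(-Ct_0\log T-CT^{2\beta}t_0^{-2H}\big)\,\P\{\|B\|_T\le r_k\}.
\]
Since $\beta<H+\frac12$, we can choose $\eta$ so that $2\beta-2H(1-\eta)<1$. The first factor is then
$\exp(-o(\tau(T)))$.

\emph{Hard traps.} Let $x_0=0,x_1,\ldots,x_n=az_k$ be the vertices of the curve of Lemma \ref{lem:corr}, so that
$n\le CT^\beta\log T$. Define
\[
f(t)=\sum_{j=0}^{n-1}(x_{j+1}-x_j)\chi(t-j),\qquad h(t)=f(nt/t_0).
\]
The function $f$ traces the curve, and its first two derivatives are bounded by a constant. If
$\|B-h\|_{t_0}\le\rho$ and $\|B-h\|_T\le r_k$, then $B$ avoids $\cO$ until time $T$.

Royen's theorem \cite{R} states that closed, symmetric, convex sets are positively correlated under a centered
Gaussian measure. It yields
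\[
\P\{\|B\|_{t_0}\le\rho,\ \|B\|_T\le r_k\}\ge\P\{\|B\|_{t_0}\le\rho\}\,\P\{\|B\|_T\le r_k\}.
\]
Combine this with Lemmas \ref{lem:sb} and \ref{lem:CM} to obtain
\[
Z_T\ge\exp\Big(-Ct_0-C\big(T^{2\beta}+T^{(1+2H)\beta}\big)t_0^{-2H}(\log T)^3\Big)\,\P\{\|B\|_T\le r_k\}.
\]
Because $\beta<H+\frac12$ and $\beta<1$, both $2\beta$ and $(1+2H)\beta$ are less than $1+2H$. So, for $\eta$ small
enough, the first factor is again $\exp(-o(\tau(T)))$.

In either case, \eqref{wait} shows that $\liminf_{T\to\infty}\tau(T)^{-1}\log Z_T\ge-\Lambda(v)$. Every
$v<d\gamma/\nu$ satisfies \eqref{vbeta} for a suitable $\beta$. Let $v\uparrow d\gamma/\nu$ along a sequence to
complete the proof.
\end{proof}

\end{document}
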